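\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Otil}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}

\title{Approximating All Laplacian Eigenvalues in Subquadratic Time\\
from Spanning Tree Counts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every fixed $0<\eps\le 1$, we estimate each of the $n$ Laplacian eigenvalues
of a weighted graph with $m$ edges within a factor $1+\eps$, in total time
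$\Otil(m+n^{2-\eps/7})$.\footnote{$\Otil(\cdot)$ hides powers of $\log n$, and
constants that depend on the parameters declared fixed.}
Earlier methods for this accuracy either take at least quadratic time, even on
sparse graphs, or may misplace some of the eigenvalues.
Our algorithm uses polylogarithmically many spanning tree counts, computed by the
algorithm of Liu, Peng and Yang, to cancel most of the variance of a stochastic
eigenvalue count. The same idea gives truly subquadratic algorithms for the
inertia and the approximate determinant of well-conditioned matrices of bounded
degree, which need not be diagonally dominant.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The eigenvalues of a graph Laplacian describe the cluster structure of the graph
and the behavior of its random walk. By the matrix tree theorem they also
determine the number of spanning trees, which is the product of the nonzero
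eigenvalues divided by $n$.

This product can now be approximated in well under quadratic time. After the
works \cite{DPPR20,CGPSSW23}, Liu, Peng and Yang \cite{LPY25} obtained a
$(1+\delta)$-approximation in time $\Otil(m^{1.5}\delta^{-1})$, and Li and Yang
\cite{LY26} improved this to $\Otil(m+n^{1.5}\delta^{-1})$. Less is known about
the eigenvalues themselves. Dense methods find them in about matrix
multiplication time \cite{BGKS20}, and a full run of the Lanczos method takes up
to $n$ matrix-vector products. There are much faster algorithms for the
\emph{distribution} of the eigenvalues, with error measured in Wasserstein
distance \cite{CKSV18,BKM22} or relative to the counts in a histogram
\cite{DPS16,MNSUW18}. These guarantees do not locate the $i$-th eigenvalue.
For example, if about half of the eigenvalues are near $1$ and the rest are near
$2$, then miscounting the first group by one can change the median by a factor
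of two.

The difficulty is that eigenvalues on one side of a gap must be counted exactly.
The count is the trace of a projection whose rank may be of order $n$.
Hutchinson's estimator \cite{Hut89} of this trace can have variance of order
$n$, so about $n$ samples are needed before the average can be rounded, and each
sample takes at least linear time. We show that spanning tree counts, which can
be estimated faster than by such sampling, remove a polynomial factor of this
variance.

\begin{theorem}
\label{thm:main}
Fix $\eps>0$, let $a=\ln(1+\eps)$, and fix $0<c<a/(\pi+2a)$.
Let $G$ be a connected undirected graph with $n$ vertices, $m$ edges and
polynomially bounded weights, and let $\lambda_1\le\dots\le\lambda_n$ be the
eigenvalues of its Laplacian, or of its normalized Laplacian.
In time $\Otil(m+n^{2-c})$ we can compute numbers $\widetilde\lambda_i$ that,
with high probability, satisfy
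\[
(1+\eps)^{-1}\lambda_i\le\widetilde\lambda_i\le(1+\eps)\lambda_i
\qquad\text{for all } i=1,\dots,n.
\]
For $\eps\le1$ one may take $c=\eps/7$.
\end{theorem}

For small constant $\eps$, we know of no earlier $O(n^{2-c})$ time algorithm even
for the median eigenvalue of a bounded-degree graph.

The method also reaches matrices outside the scope of the tree counting
algorithms. Write $|M|$ for the entrywise absolute value of a matrix $M$.

\begin{theorem}
\label{thm:general}
Let $M$ be a real $n\times n$ matrix with $m$ nonzero entries and
$\|\,|M|\,\|_2\le1$. The following tasks can be done with high probability.
\begin{enumerate}
\item[(a)] Fix $0<\eps\le1$. If $M$ is symmetric, then all its eigenvalues can be
estimated to additive error $\eps$ in time $\Otil(m+n^{2-\eps/7})$.
In particular, if all nonzero eigenvalues exceed $2\eps$ in magnitude, then we
obtain the exact rank and inertia of $M$.
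\item[(b)] For every fixed $\kappa\ge1$ there is $c>0$ such that, if $m=\Otil(n)$,
all singular values of $M$ are at least $1/\kappa$, and $1/\poly(n)\le\delta<1$,
then $|\det M|$ can be estimated within a factor $1+\delta$ in time
$\Otil(n^{2-c}\delta^{-2})$.
\end{enumerate}
\end{theorem}

We have $\|\,|M|\,\|_2=\|M\|_2$ for nonnegative matrices, and
$\|\,|M|\,\|_2\le\sqrt d\,\|M\|_2$ when every row and column has at most $d$
nonzeros. So, after scaling, part (a) covers all adjacency matrices, and part (b)
covers all matrices of bounded degree and bounded condition number.

These bounds fall short of almost-linear time. The saving in the exponent
vanishes as $\eps\to0$, and we do not speed up spanning tree counting itself.
Several ingredients are classical. Subtracting a simpler function to reduce the
variance of a trace estimator is used in lattice field theory \cite{TDLY98} and
in multilevel trace estimation \cite{HT22}. Inverting a Stieltjes transform by
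deconvolution on a logarithmic scale is treated in \cite{HW55}, and our step
filter is built from Dolph's window \cite{Dol46}. Our contribution is to combine
them with fast tree counting so that the saving is polynomial on every graph.

\section{Preliminaries}
\label{sec:prelims}

Graphs have no loops or parallel edges, and polynomially bounded weights lie in
$[n^{-O(1)},n^{O(1)}]$. We assume that $n$ exceeds a constant depending on the
fixed parameters. Every number that we compute has magnitude $\poly(n)$ and is
needed to additive error $1/\poly(n)$, so $O(\log n)$ bits suffice.

The \emph{excess} of row $i$ of a symmetric matrix $M$ is
$M_{ii}-\sum_{j\ne i}|M_{ij}|$. The matrix is \emph{SDD} if all excesses are
nonnegative. We call it \emph{bounded SDD} if all entries have magnitude
$n^{O(1)}$ and all excesses are at least $n^{-O(1)}$. The eigenvalues of a bounded
SDD matrix lie in $[n^{-O(1)},n^{O(1)}]$. If $A$ and $B$ are bounded SDD and
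$|s|=O(\log n)$, then so is $B+e^{-s}A$. An SDD matrix with $m$ nonzeros factors
as $C^\top C$, where $C$ has $O(m)$ rows with at most two nonzeros each: one row
for each nonzero off-diagonal pair and one for each positive excess.

We use the following result as a black box.

\begin{theorem}[{\cite[Theorem 1]{LPY25}}]
\label{thm:lpy}
Given a connected graph with $m$ edges and polynomially bounded weights, and
$0<\delta<1$, the total weight of its spanning trees can be approximated within a
factor $1+\delta$, with high probability, in time $\Otil(m^{1.5}\delta^{-1})$.
\end{theorem}

We also need SDD solvers \cite{ST14}, and the fact that for fixed $\gamma>0$ one
can find in time $\Otil(m)$ a graph with $\Otil(n)$ edges whose Laplacian
quadratic form is within a factor $e^{\gamma}$ of that of a given graph
\cite{SS11}. The next lemma puts the three tools in the form that we use.

\begin{lemma}
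\label{lem:tools}
Let $M$ be bounded SDD with $m$ nonzeros. With high probability we can:
\begin{enumerate}
\item[(i)] compute $M^{-1}b$ to error $\|b\|_2/\poly(n)$ in time $\Otil(m)$;
\item[(ii)] compute $\ln\det M$ to additive error $\delta\in[1/\poly(n),1)$ in
time $\Otil(m^{1.5}\delta^{-1})$;
\item[(iii)] for fixed $\gamma>0$, compute in time $\Otil(m)$ a bounded SDD matrix
$M'$ with $\Otil(n)$ nonzeros and $e^{-\gamma}M\preceq M'\preceq e^{\gamma}M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is \cite{ST14}. For the other parts, first delete the off-diagonal
entries whose magnitude is below a small enough $1/\poly(n)$. This changes the
quadratic form by a factor $1\pm1/\poly(n)$, which is negligible.
Write $M=D-P+N$, where $D$ is diagonal and $P,N$ are nonnegative, with zero
diagonals and disjoint supports. Following Gremban \cite{Gre96}, let
\[
M_1=D-P-N,\qquad
M_2=\begin{pmatrix}D-P&-N\\-N&D-P\end{pmatrix}.
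\]
Each is the Laplacian of a connected graph with the row and column of a root
removed, where the root is joined to every vertex with weight equal to its
excess. So both determinants are spanning tree counts. The matrix $M_2$ acts as
$M_1$ on vectors $(x,x)$ and as $M$ on vectors $(x,-x)$. Hence
$\det M=\det M_2/\det M_1$, and Theorem~\ref{thm:lpy} gives (ii).

For (iii), sparsify the graph of $M_2$ within a factor $e^{\gamma/2}$, and remove
the root to obtain $M_2'$. Let $Jx=(x,-x)$. Then $\frac12J^\top M_2'J$ is within a
factor $e^{\gamma/2}$ of $\frac12J^\top M_2J=M$. Its quadratic form is a
nonnegative combination of $\Otil(n)$ terms $(x_i\pm x_j)^2$ and $x_i^2$, so it is
SDD. Adding a small enough $1/\poly(n)$ multiple of $I$ gives $M'$.
\end{proof}

Throughout Sections~\ref{sec:overview} and~\ref{sec:filters}, $A$ and $B$ are
bounded SDD matrices with $m\ge n$ nonzeros in total. The \emph{eigenvalues of the
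pair} $(A,B)$ are those of $X=B^{-1/2}AB^{-1/2}$. We write them as
$e^{u_1}\le\dots\le e^{u_n}$. From the entries and excesses we can compute a bound
$1\le U=O(\log n)$ with $|u_i|\le U$ for all $i$. For a function $f$ we write
\[
\cS(f)=\sum_{i=1}^n f(u_i).
\]

\section{Overview}
\label{sec:overview}

To count the $u_i$ below a threshold, we estimate $\cS(F)$ to error less than
$1/2$, where $F$ is a smoothed step function. Spanning tree counts give us the
sums $\cS(f)$ for a different family of functions. Let $\ell(v)=\ln(1+e^v)$ and
$\Phi(s)=\ln\det(B+e^{-s}A)$. Then
\begin{equation}
\label{eq:phi}
\sum_{i=1}^n\ell(u_i-s)=\ln\det(I+e^{-s}X)=\Phi(s)-\ln\det B.
\end{equation}
Writing a step as a combination of shifts of $\ell$ takes large coefficients,
which amplify the errors in the counts. This cost is governed by the frequencies
that occur in the step.

\begin{definition}
\label{def:filter}
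An \emph{$(\Omega,K)$-filter} is a function $f:\R\to\R$ given as a finite sum
$f(u)=\sum_\xi a_\xi e^{\ii\xi u}$, with real frequencies $|\xi|\le\Omega$ and
$\sum_\xi|a_\xi|\le K$.
\end{definition}

All filters in this paper have $\Otil(1)$ terms, which are stored explicitly, and
we always take $K\ge1$. Translating a filter does not change its parameters. In a
product of filters, the values of $\Omega$ add and the values of $K$ multiply.

The key lemma says that frequency $\Omega$ costs a factor $e^{\pi\Omega}$. We
state it for two kernels, one suited to linear system solves and one to
determinants. With $\sigma(v)=\ell'(v)=e^v/(1+e^v)$ and a step size $\tau>0$, let
\[
k_1(v)=\frac{\sigma(v+\tau/2)-\sigma(v-\tau/2)}{\tau},\qquad
k_2(v)=\frac{\ell(v+\tau)-2\ell(v)+\ell(v-\tau)}{\tau^2}.
\]

\begin{lemma}
\label{lem:deconv}
Let $f$ be an $(\Omega,K)$-filter and $r\in\{1,2\}$. Let $W\ge\max\{\Omega,1\}$,
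$\tau=1/W$, and $\Gamma=\{s\in\tau\Z:|s|\le U+5W\}$. There are explicit real
coefficients $c_s$ with $|c_s|\le2\tau Ke^{\pi\Omega}$ such that
\[
\Bigl|f(u)-\sum_{s\in\Gamma}c_s\,k_r(u-s)\Bigr|=O(Ke^{-W})
\qquad\text{for all }|u|\le U.
\]
\end{lemma}

\begin{proof}
The kernel $k=k_r$ is the logistic density $\sigma'$ convolved $r$ times with the
uniform density on $[-\tau/2,\tau/2]$. Since $\sigma'(v)\le e^{-|v|}$ and
$\tau\le1$, we have $0\le k(v)\le e^{1-|v|}$. The logistic density has
characteristic function $\pi\xi/\sinh(\pi\xi)$, so
\[
\widehat k(\xi):=\int_\R k(v)e^{-\ii\xi v}\,dv
=\frac{\pi\xi}{\sinh(\pi\xi)}\left(\frac{\sin(\tau\xi/2)}{\tau\xi/2}\right)^{r}.
\]
Thus $|\widehat k(\xi)|=O(e^{-|\xi|})$ for all $\xi$. For $|\xi|\le\Omega$ we have
$|\tau\xi/2|\le1/2$, and the inequality $\sinh x\le xe^x$ for $x\ge0$ gives
$\widehat k(\xi)\ge\frac12e^{-\pi\Omega}$.

Fix $|\xi|\le\Omega$ and $|u|\le U$. Poisson summation for $k(v)e^{-\ii\xi v}$
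gives
\[
\tau\sum_{s\in\tau\Z}e^{\ii\xi s}k(u-s)
=\sum_{j\in\Z}\widehat k(\xi+2\pi jW)\,e^{\ii(\xi+2\pi jW)u}.
\]
On the left, the terms with $s\notin\Gamma$ have $|u-s|>5W$, so they contribute
$O(e^{-5W})$. On the right, the terms with $j\ne0$ have $|\xi+2\pi jW|\ge5|j|W$,
so they also contribute $O(e^{-5W})$. Dividing by $\widehat k(\xi)$, we get
\[
\Bigl|e^{\ii\xi u}-\sum_{s\in\Gamma}
\frac{\tau e^{\ii\xi s}}{\widehat k(\xi)}\,k(u-s)\Bigr|
=O(e^{\pi\Omega-5W})=O(e^{-W}).
\]
Multiply by $a_\xi$, sum over $\xi$, and take real parts. This proves the lemma
with $c_s=\tau\,\mathrm{Re}\sum_\xi a_\xi e^{\ii\xi s}/\widehat k(\xi)$.
\end{proof}

A filter with frequencies up to $\Omega$ can match a step to error about
$e^{-h\Omega}$ outside a window of half-width $h$. Exact counting needs error
below $1/n$, and then $e^{\pi\Omega}\approx n^{\pi/h}$ is far too large. So we use
two filters. An accurate filter $F$ defines the count. A rough filter $f$, with a
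much smaller $\Omega$, stays within about $e^{-h\Omega}$ of $F$, even inside the
window. In
\[
\cS(F)=\cS(f)+\cS(F-f),
\]
we estimate the first term from tree counts and the second by random probing.
On sparse inputs the two costs are about $n^{1.5}e^{\pi\Omega}$ and
$n^2e^{-2h\Omega}$. Both are subquadratic when $\Omega$ is a small multiple of
$\ln n$. Section~\ref{sec:filters} gives the two estimators and the two filters,
and Section~\ref{sec:algorithm} puts them together.

\section{Using and Constructing Filters}
\label{sec:filters}

In the first two lemmas of this section, $\Omega=O(\log n)$, $K\le\poly(n)$ and
$1/\poly(n)\le\delta<1$. We apply Lemma~\ref{lem:deconv} with $W$ a large enough
multiple of $\log n$, which makes its error any desired $1/\poly(n)$. Then
$|\Gamma|=O(\log^2n)$, and every matrix $B+e^{-s}A$ that appears is bounded SDD.

\subsection{Summing Filters with Low Frequencies}

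\begin{lemma}
\label{lem:low}
Given an $(\Omega,K)$-filter $f$, we can compute $\cS(f)$ to additive error
$\delta$, with high probability, in time
$\Otil(m^{1.5}Ke^{\pi\Omega}\delta^{-1})$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:deconv} with $r=2$ and error at most $\delta/(2n)$, and sum
over the $u_i$. By \eqref{eq:phi}, $\cS(f)$ is within $\delta/2$ of
\[
\sum_{s\in\Gamma}c_s\,\frac{\Phi(s-\tau)-2\Phi(s)+\Phi(s+\tau)}{\tau^2}.
\]
This involves $O(\log^2n)$ values of $\Phi$, with coefficients of total magnitude
at most $8|\Gamma|WKe^{\pi\Omega}$. Compute each value to error
$\delta/(16|\Gamma|WKe^{\pi\Omega})$ by Lemma~\ref{lem:tools}(ii).
\end{proof}

\subsection{Summing Filters with Small Values}

Large coefficients are harmless for random probing, because the time to solve a
linear system is logarithmic in the accuracy. The number of samples depends only
on the values of the filter on the spectrum.

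\begin{lemma}
\label{lem:small}
Given an $(\Omega,K)$-filter $g$ and a bound $\eta\ge\max_i|g(u_i)|$, we can
compute $\cS(g)$ to additive error $\delta$, with high probability, in time
$\Otil(m+mn\eta^2\delta^{-2})$.
\end{lemma}

\begin{proof}
Factor $B=C^\top C$ as in Section~\ref{sec:prelims}. The matrix $Q=CB^{-1/2}$ has
orthonormal columns, so $H=Q\,g(\ln X)\,Q^\top$ has trace $\cS(g)$ and
$\|H\|_F^2\le n\eta^2$. Let $z$ have independent uniform $\pm1$ entries. Then
$z^\top Hz$ has mean $\cS(g)$ and variance $2\sum_{j\ne j'}H_{jj'}^2\le2n\eta^2$.
By Chebyshev's inequality and a Chernoff bound, the median of $O(\log n)$
averages, each of $O(1+n\eta^2\delta^{-2})$ samples, is within $\delta/2$ of
$\cS(g)$ with high probability.

It remains to evaluate one sample to error $\delta/2$ in time $\Otil(m)$. Let
$b=C^\top z$, and for the analysis let $y=Q^\top z=B^{-1/2}b$. Then
$z^\top Hz=y^\top g(\ln X)\,y$ and $\|y\|_2^2\le\|z\|_2^2=O(m)$. Define
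\[
\rho(s)=b^\top(B+e^{-s}A)^{-1}b=y^\top(I+e^{-s}X)^{-1}y.
\]
Since $1/(1+e^{u-s})=1-\sigma(u-s)$, we have
\[
y^\top k_1(\ln X-sI)\,y=\frac{\rho(s+\tau/2)-\rho(s-\tau/2)}{\tau}.
\]
By Lemma~\ref{lem:deconv} with $r=1$, the sample $z^\top Hz$ is therefore within
$\delta/4$ of a combination of $O(\log^2n)$ values of $\rho$, with coefficients of
magnitude $\poly(n)$. Lemma~\ref{lem:tools}(i) gives each value to a small enough
error $1/\poly(n)$ in time $\Otil(m)$.
\end{proof}

\subsection{Constructing Step Filters}

We obtain the rough filter by smoothing a square wave with a Chebyshev window.

\begin{lemma}
\label{lem:step}
Let $R,\Omega\ge1$ and $0<h\le R$, and put $\eta=60R\Omega e^{-h\Omega}$. There is
an explicit $(\Omega,3R\Omega)$-filter $f:\R\to[0,1]$, with at most $3R\Omega$
terms, such that $f\ge1-\eta$ on $[-R,-h]$ and $f\le\eta$ on $[h,R]$.
\end{lemma}

\begin{proof}
Let $P=4R$ and $d=\lfloor\Omega P/(2\pi)\rfloor$, so that $2d+1\le3R\Omega$. With
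$T_d$ the Chebyshev polynomial of degree $d$, define
\[
\psi(u)=T_d\!\left(\frac{\cos(\pi u/P)}{\cos(\pi h/P)}\right)^{2}.
\]
As $T_d^2$ is even, $\psi$ is a polynomial of degree $d$ in $\cos(2\pi u/P)$. So it
has period $P$, and its frequencies $2\pi j/P$, $|j|\le d$, lie in
$[-\Omega,\Omega]$. For $h\le|u|\le P/2$ the argument of $T_d$ lies in $[0,1]$, so
$\psi(u)\le1$. For $x=\pi h/P\le\pi/4$ we have $1/\cos x\ge e^{x^2/2}\ge\cosh x$,
and therefore
\[
\psi(0)\ge\cosh^2(dx)\ge\tfrac14e^{2dx}\ge\tfrac14e^{h\Omega-\pi/2}
\ge\tfrac1{20}e^{h\Omega}.
\]
Let $\bar\psi$ be the mean of $\psi$ over a period. Because $\psi\ge0$, each
Fourier coefficient of $\psi$ has magnitude at most $\bar\psi$. Hence
$\bar\psi\ge\psi(0)/(2d+1)\ge1/\eta$. If $Y$ has density $\psi/(P\bar\psi)$ on
$[-P/2,P/2]$, it follows that $\Pr[|Y|\ge h]\le1/\bar\psi\le\eta$.

Let $q$ be the $P$-periodic function equal to $1$ on $[-P/2,0)$ and to $0$ on
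$[0,P/2)$, and set $f(u)=\E[q(u-Y)]\in[0,1]$. This is a periodic convolution with
$\psi$, so it has only the $2d+1$ frequencies above, each with a coefficient of
magnitude at most $1$. If $h\le|u|\le R$ and $|Y|<h$, then $u-Y$ has the sign of
$u$ and magnitude below $P/2$, so $q(u-Y)=q(u)$. Thus $|f(u)-q(u)|\le\eta$ for
these $u$.
\end{proof}

The accurate filter follows $f$ inside the window, and is pushed to $1$ or $0$
just outside it. For this reason we need no assumption about gaps in the spectrum.

\begin{lemma}
\label{lem:sharpen}
Fix $h,\gamma>0$, let $R,\Omega=O(\log n)$, and let $f$ and $\eta$ be as in
Lemma~\ref{lem:step}. There is an explicit $(O(\log n),\Otil(1))$-filter
$F:\R\to[0,1]$ such that, for all $|u|\le R$:
\begin{enumerate}
\item[(i)] $F(u)\ge1-n^{-2}$ if $u\le-h-2\gamma$, and $F(u)\le2n^{-2}$ if
$u\ge h+2\gamma$;
\item[(ii)] $|F(u)-f(u)|\le\max\{\eta,n^{-2}\}$.
\end{enumerate}
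\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:step} with $(R+h+\gamma,\ \gamma,\ 3\gamma^{-1}\ln n)$ in
place of $(R,h,\Omega)$. This gives a filter $g$ with error
$O(n^{-3}\log^2n)\le n^{-2}$. Put $g_-(u)=g(u+h+\gamma)$ and
$g_+(u)=g(u-h-\gamma)$. For $|u|\le R$, up to error $n^{-2}$,
\[
g_-(u)=\begin{cases}1&\text{if }u\le-h-2\gamma,\\0&\text{if }u\ge-h,\end{cases}
\qquad
g_+(u)=\begin{cases}1&\text{if }u\le h,\\0&\text{if }u\ge h+2\gamma.\end{cases}
\]
Define $F=g_-+(1-g_-)\,g_+f$. This is a filter with the stated parameters, it
takes values in $[0,1]$, and $g_-\le F\le g_-+g_+$ gives (i). For (ii), write
\[
F-f=g_-(1-f)-(1-g_-)(1-g_+)f.
\]
The first product is at most $\eta$ when $u\le-h$, and at most $n^{-2}$ otherwise.
The second is at most $\eta$ when $u\ge h$, and at most $n^{-2}$ otherwise. Both
are nonnegative, which proves (ii).
\end{proof}

\section{Algorithm and Analysis}
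\label{sec:algorithm}

The algorithm in Figure~\ref{fig:alg} works for any pair of bounded SDD matrices.
It sparsifies the pair, counts eigenvalues at $O(\log n)$ thresholds, and reads
off the $i$-th eigenvalue from the first threshold whose count reaches $i$.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.95\textwidth}
$\textsc{ApproxSpectrum}(A,B,h,\gamma)$: Given bounded SDD matrices $A,B$ and
constants $h,\gamma>0$, returns every eigenvalue of the pair within a factor
$e^{h+5\gamma}$, with high probability.
\begin{enumerate}
\item Replace $A$ and $B$ by their sparsifiers from Lemma~\ref{lem:tools}(iii),
and compute $U$ for the new pair.
\item Set $R=2U+h+5\gamma$ and $\Omega=\dfrac{\ln n}{2(\pi+2h)}$. Construct $f$
and $F$ by Lemmas~\ref{lem:step} and~\ref{lem:sharpen}.
\item For each threshold $\theta\in\gamma\Z$ with $|\theta|\le U+h+5\gamma$,
writing $f_\theta(u)=f(u-\theta)$ and $F_\theta(u)=F(u-\theta)$:
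\begin{enumerate}
\item Estimate $\cS(f_\theta)$ to error $1/8$ by Lemma~\ref{lem:low}.
\item Estimate $\cS(F_\theta-f_\theta)$ to error $1/8$ by Lemma~\ref{lem:small}.
\item Let $\widetilde N(\theta)$ be the integer nearest to the sum of the two
estimates.
\end{enumerate}
\item For $i=1,\dots,n$, return $e^{\widetilde u_i}$, where $\widetilde u_i$ is
the smallest threshold with $\widetilde N(\widetilde u_i)\ge i$.
\end{enumerate}
\end{minipage}}
\caption{Estimating all eigenvalues of a pair of bounded SDD matrices.}
\label{fig:alg}
\end{figure}

\begin{lemma}
\label{lem:pair}
Fix $\eps$ and $c$ as in Theorem~\ref{thm:main}. Given bounded SDD matrices $A,B$
with $m$ nonzeros, we can estimate every eigenvalue of the pair $(A,B)$ within a
factor $1+\eps$, with high probability, in time $\Otil(m+n^{2-c})$.
\end{lemma}

\begin{proof}
Recall that $a=\ln(1+\eps)$ and $c<a/(\pi+2a)$. Choose a constant $\gamma>0$ such
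that $h=a-5\gamma$ is positive and $h/(\pi+2h)\ge c$, and run
$\textsc{ApproxSpectrum}(A,B,h,\gamma)$.

We first bound the error. By the Courant--Fischer theorem, step 1 moves the
logarithm of each eigenvalue by at most $2\gamma$. From now on the $u_i$ belong to
the sparsified pair. Let $N(t)=|\{i:u_i\le t\}|$. Every threshold satisfies
$|u_i-\theta|\le R$ for all $i$, so Lemma~\ref{lem:sharpen}(i) and $0\le F\le1$
give
\[
N(\theta-h-2\gamma)-\frac1n\le\cS(F_\theta)\le N(\theta+h+2\gamma)+\frac2n.
\]
With high probability, for every $\theta$ the two estimates add up to within $1/4$
of $\cS(F_\theta)$. Since $N$ takes integer values and $1/4+2/n<1/2$, rounding
yields
\begin{equation}
\label{eq:sandwich}
N(\theta-h-2\gamma)\le\widetilde N(\theta)\le N(\theta+h+2\gamma).
\end{equation}
In particular $\widetilde N$ is $0$ at the smallest threshold and $n$ at the
largest. So $\widetilde u_i$ exists, $\widetilde u_i-\gamma$ is also a threshold,
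and $\widetilde N(\widetilde u_i-\gamma)<i\le\widetilde N(\widetilde u_i)$. By
\eqref{eq:sandwich},
\[
N(\widetilde u_i-h-3\gamma)<i\le N(\widetilde u_i+h+2\gamma),
\]
which implies $|u_i-\widetilde u_i|\le h+3\gamma$. Together with step 1, the error
in the logarithm is at most $h+5\gamma=a$.

We now bound the running time. Step 1 takes time $\Otil(m)$ and leaves $\Otil(n)$
nonzeros. There are $O(\log n)$ thresholds, and steps 2 and 4 take time
$\Otil(n)$. As $f_\theta$ is an $(\Omega,\Otil(1))$-filter, step 3(a) takes time
\[
\Otil\bigl(n^{1.5}e^{\pi\Omega}\bigr)
=\Otil\bigl(n^{1.5+\frac{\pi}{2(\pi+2h)}}\bigr)
=\Otil\bigl(n^{2-\frac{h}{\pi+2h}}\bigr).
\]
By Lemma~\ref{lem:sharpen}(ii), $F_\theta-f_\theta$ is an
$(O(\log n),\Otil(1))$-filter whose magnitude at every $u_i$ is
$\Otil(e^{-h\Omega})$. So step 3(b) takes time
\[
\Otil\bigl(n+n^2e^{-2h\Omega}\bigr)=\Otil\bigl(n^{2-\frac{h}{\pi+2h}}\bigr).
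\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $L$ be the Laplacian. Take $B=I$ for the Laplacian spectrum, and let $B$ be
the diagonal matrix of weighted degrees for the normalized spectrum. Then the
$\lambda_i$ are the eigenvalues of $B^{-1/2}LB^{-1/2}$, and $\lambda_1=0$. A
nonzero $x$ with $\one^\top Bx=0$ has entries of both signs. Applying
Cauchy--Schwarz along a path between its largest and smallest entries gives
$x^\top Lx\ge w_{\min}\|x\|_\infty^2/n$, where $w_{\min}$ is the least edge weight.
Hence $\lambda_2\ge\lambda_*:=w_{\min}/(n^2\max_iB_{ii})\ge n^{-O(1)}$.

Choose a constant $\eps'<\eps$ for which $c$ is still admissible, and define $\mu$
by $(1+\eps')(1+\mu/\lambda_*)=1+\eps$. The pair $(L+\mu B,B)$ is bounded SDD and
has eigenvalues $\lambda_i+\mu$. Apply Lemma~\ref{lem:pair} to it with accuracy
$\eps'$, and replace the first output by $0$. All outputs are then within a factor
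$1+\eps$ of the $\lambda_i$.

Finally, $a/(\pi+2a)$ is a concave function of $\eps$ that vanishes at $0$ and
exceeds $0.153>1/7$ at $\eps=1$. So it exceeds $\eps/7$ on $(0,1]$.
\end{proof}

For a general matrix $M$, we form an SDD pair whose eigenvalues are a monotone
function of those of $M$.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Suppose first that $M$ is symmetric, with eigenvalues $\mu_1\le\dots\le\mu_n$.
They lie in $[-1,1]$ because $\|M\|_2\le\|\,|M|\,\|_2$. Let
$t=\lceil\log_2n\rceil$, and compute $v=\sum_{j=0}^{t}2^{-j}|M|^j\one$ in time
$\Otil(m+n)$. The entries of $|M|^j\one$ lie in $[0,\sqrt n]$. So
$1\le v_i\le2\sqrt n$ and, entrywise,
\[
|M|v=2(v-\one)+2^{-t}|M|^{t+1}\one\le2v-\one.
\]
Let $V$ be the diagonal matrix with entries $v_i$, and set $A=V(2I+M)V$ and
$B=V(2I-M)V$. Row $i$ of either matrix has excess at least
$v_i(2v-|M|v)_i\ge1$, so both are bounded SDD. The eigenvalues of this pair
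satisfy
\begin{equation}
\label{eq:tanh}
e^{u_i}=\frac{2+\mu_i}{2-\mu_i},\qquad\text{that is,}\qquad
\mu_i=2\tanh(u_i/2).
\end{equation}

For (a), Lemma~\ref{lem:pair} with $c=\eps/7$ gives each $u_i$ to error
$\ln(1+\eps)\le\eps$, and the map $u\mapsto2\tanh(u/2)$ is $1$-Lipschitz. If all
nonzero $\mu_i$ exceed $2\eps$ in magnitude, then comparing the estimates with
$\pm\eps$ tells us which eigenvalues are negative, zero and positive.

For (b), replace $M$ by
$\bigl(\begin{smallmatrix}0&M\\M^\top&0\end{smallmatrix}\bigr)$. This preserves
the hypotheses and squares $|\det M|$, so we may assume that $M$ is symmetric. By
\eqref{eq:tanh} we have $1/\kappa\le|u_i|\le\ln3$. Hence every $\cos u_i$ lies in
the interval $\mathcal I=[\cos(\ln3),\cos(1/\kappa)]\subset(0,1)$, and
\[
\ln|\det M|=\sum_{i=1}^n\varphi(\cos u_i),\qquad
\varphi(x)=\ln\bigl(2\tanh(\tfrac12\arccos x)\bigr).
\]
The function $\varphi$ is analytic in a neighborhood of $\mathcal I$. So its
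Chebyshev interpolant $p_d$ of degree $d$ on $\mathcal I$ has error
$O(e^{-\alpha d})$ there, for some $\alpha>0$ \cite[Theorem 8.2]{Tre13}. In
particular $p_d=O(1)$ on $\mathcal I$. By the extremal growth property of
Chebyshev polynomials, $p_d=O(e^{\beta d})$ on $[-1,1]$ for some $\beta>0$. All of
these constants depend only on $\kappa$. It follows that $f_d(u)=p_d(\cos u)$ is a
$(d,O(de^{\beta d}))$-filter.

Let $d=\lfloor\ln n/(4(\beta+\pi))\rfloor$. Choose $d'\ge d$ with $d'=O(\log n)$
such that $\cS(f_{d'})$ is within $\delta/6$ of $\ln|\det M|$.
Lemma~\ref{lem:low} estimates $\cS(f_d)$ to error $\delta/6$ in time
$\Otil(n^{1.75}\delta^{-1})$. The filter $f_{d'}-f_d$ has parameters
$(O(\log n),\poly(n))$ and magnitude $O(e^{-\alpha d})$ at every $u_i$. So
Lemma~\ref{lem:small} estimates $\cS(f_{d'}-f_d)$ to error $\delta/6$ in time
$\Otil(n+n^2e^{-2\alpha d}\delta^{-2})$. The total error is at most
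$\delta/2\le\ln(1+\delta)$, and (b) holds with
$c=\min\{1/4,\ \alpha/(2(\beta+\pi))\}$.
\end{proof}

\end{document}
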